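\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\EE}{\mathbb E}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\x}{\bm x}
\newcommand{\y}{\bm y}
\newcommand{\z}{\bm z}
\newcommand{\bu}{\bm u}
\newcommand{\bv}{\bm v}
\newcommand{\bw}{\bm w}
\newcommand{\bh}{\bm h}
\newcommand{\be}{\bm e}
\newcommand{\ve}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\le}{\leqslant}
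\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{A short proof of the Artin--Davenport conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bonolis, Browning, Glas and Wang have proved that every rational cubic form in
at least ten variables is isotropic. We give a much shorter proof. The complete
exponential sums in the circle method are controlled by two estimates, one for
cube-free moduli and one for cubefull moduli, which can be multiplied
together directly. Singular support, the dimension growth theorems and
interpolation between competing bounds are no longer needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cubic form in ten variables has a nontrivial zero over every $p$-adic field,
by work of Demyanov \cite{Dem} and Lewis \cite{Lew}, and examples built from
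norm forms show that nine variables are too few. Artin and Davenport predicted
that ten variables also suffice over $\QQ$. Davenport \cite{Dav} reached
sixteen and Heath-Brown \cite{HB07} fourteen, while the prediction was confirmed
for nonsingular forms by Heath-Brown \cite{HB83}. The general case was settled
recently by Bonolis, Browning, Glas and Wang \cite{BBGW}.

\begin{thm}\label{thm:main}
Let $n\ge10$ and let $F\in\ZZ[x_1,\dots,x_n]$ be a cubic form. Then $F(\x)=0$
for some nonzero $\x\in\ZZ^n$.
\end{thm}

The proof in \cite{BBGW} is the only one known to us, and our aim is to give a
simpler one. Apart from standard algebraic geometry and number theory, we
quote only the theorem of Demyanov and Lewis, the $\delta$-method
(Proposition~\ref{prop:delta}), and the classical theorems on \'etale cohomology
listed in \S\ref{sec:strata}. Everything that we borrow from \cite{BBGW} is
proved here.

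\subsection*{Overview of the paper}

We may take $n=10$, by setting the other variables equal to zero. The outer
strategy is that of \cite{BBGW}. We suppose that $F$ is \emph{anisotropic},
meaning that it has no nontrivial rational zero, and extract enough geometric
information for the circle method to produce a zero after all. Put
\[
S_q(\bv)=\sum_{a\in(\ZZ/q\ZZ)^*}\ \sum_{\x\bmod q}e_q(aF(\x)+\bv\cdot\x).
\]
As in \cite[Proposition~11.1]{BBGW}, the central task is to beat the bound
$R^{10}$ for the sum of $|S_q(\bv)|$ over $q\le R$ and over $\bv$ in a cube of
side $R^{1/3}$. Square-root cancellation would give $R^{59/6}$. This task
occupies most of \cite{BBGW}. We carry it out by means of three observations.

The first concerns moduli $p$ and $p^2$. Let $\bv$ be a general point of a cone
of codimension $m$, with conormal space $M$. In \S\ref{sec:pointwise} we show
that the loss over square-root cancellation at $\bv$ is governed by the
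singular locus of $F|_M$. If $\bv$ is rational then $F|_M$ is anisotropic, and
the loss is at most $q^{m/3}$. This is exactly offset by the scarcity of such
$\bv$ in a cube of side $q^{1/3}$. Restriction to conormal spaces occurs in
\cite[Proposition~4.1]{BBGW}, but only for the most singular hyperplane sections.
The other strata are treated there by singular support, second moments and
bounds towards the dimension growth conjecture, all of which we can omit.

The second is a version of Ekedahl's geometric sieve \cite{Eke} in which the
coordinates of $\bv$ are chosen one at a time (\S\ref{sec:cubefree}). It
handles all strata, all sizes of modulus, and both equations and congruences
in a single count. It replaces \cite[Proposition~2.9 and \S10]{BBGW}, and it
allows a different congruence condition on each coordinate.

The third is a lifting inequality for the kernel of the Hessian modulo prime
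powers, Lemma~\ref{lem:lift}. For cubefull $r$, the idea of majorising
$|S_r(\bv)|$ by a function of period about $r^{1/3}$ comes from
\cite[\S7]{BBGW}. The bound obtained there saves no power of $r$, and has to be
interpolated with a second bound proved by Poisson summation. In
\S\ref{sec:cubefull} the lifting inequality, together with the freedom to use
different periods in different coordinates, gives a power saving outright. The
two kinds of moduli are then combined in a few lines in \S\ref{sec:mixed}, and
\S\ref{sec:circle} completes the proof.

\subsection*{Conventions}

Implied constants may depend on $F$, on choices made in terms of $F$, and on
the parameters $\ve$ and $N$. A prime is \emph{large} if it exceeds a suitable
constant depending only on $F$. A \emph{cone} is a locally closed subset of
affine space that is stable under nonzero scalars. We fix integral models of
all varieties over $\QQ$ that occur. We often use the following consequence of
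the constructibility of fibre dimension: if all geometric fibres of a morphism
of $\QQ$-varieties have dimension at most $d$, then for large $p$ every fibre
over an $\FF_p$-point has $O(p^d)$ points over $\FF_p$.

\section{Geometry of anisotropic cubic forms}\label{sec:geometry}

In the first three lemmas $F$ is an anisotropic integral cubic form in any
number $m$ of variables. Let $H(\x)$ be its Hessian matrix and put
$\Phi(\x,\y,\z)=\y^tH(\x)\z$. This trilinear form is symmetric, and
\[
H(\x)\x=2\nabla F(\x),\qquad \Phi(\x,\x,\x)=6F(\x).
\]
We write $\Sing F\subset\A^m$ for the zero set of $\nabla F$. Varieties and
subspaces in this section are taken over $\Qbar$. The results, and the systems
of weights used to prove them, are essentially those of \cite[\S3]{BBGW}. The
first says that $F$ is semistable. It also follows from a theorem of Kempf
\cite{Kem}, but over $\QQ$ the geometry of numbers is enough.

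\begin{lemma}\label{lem:weights}
Let $\be_1,\dots,\be_m$ be a basis of $\Qbar^m$, with integer weights
$w_1,\dots,w_m$. Suppose that $\Phi(\be_i,\be_j,\be_k)=0$ whenever
$w_i+w_j+w_k<0$. Then $w_1+\dots+w_m\ge0$.
\end{lemma}

\begin{proof}
The basis is defined over a number field, which we embed in $\QQ_p$ for some
split prime $p$. For $h\ge1$ consider the lattice
\[
\Lambda_h=\ZZ[1/p]^m\cap\bigoplus_i\ZZ_p\,p^{hw_i}\be_i.
\]
Its covolume in $\RR^m$ is a constant times $p^{h\sum w_i}$. By hypothesis $F$ is
$p$-adically bounded on $\Lambda_h$, uniformly in $h$, so that
$F(\Lambda_h)\subset c^{-1}\ZZ$ for a fixed integer $c$. If $\sum w_i<0$ and $h$ is
big enough, Minkowski's theorem gives a nonzero $\x\in\Lambda_h$ with
$|F(\x)|<1/c$. Then $F(\x)=0$, which is impossible.
\end{proof}

The next lemma goes back to Davenport \cite{Dav}; compare
\cite[Lemma~3.1]{BBGW}.

\begin{lemma}\label{lem:tangent}
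Let $U$ be a subspace of $\Qbar^m$ and put
$U_{\x}=\{\y\in U:\Phi(\x,\y,U)=0\}$. If $\x$ is a general point of an
irreducible variety $Z\subset\A^m$, then $\Phi(T_{\x}Z,U_{\x},U_{\x})=0$.
\end{lemma}

\begin{proof}
The spaces $U_{\x}$ form a vector bundle on a smooth dense open subset of $Z$.
Local sections $\y,\z$ satisfy $\Phi(\x,\y,\z)=0$, and so
$\Phi(\mathrm d\x,\y,\z)+\Phi(\x,\mathrm d\y,\z)+\Phi(\x,\y,\mathrm d\z)=0$.
The last two terms vanish, since $\mathrm d\y$ and $\mathrm d\z$ take values in $U$.
\end{proof}

\begin{lemma}\label{lem:sing}
We have $\dim\Sing F\le\max\{0,2m/3-1\}$.
\end{lemma}

\begin{proof}
Let $\x$ be a general point of a component of dimension $s\ge1$, with tangent
space $T$. Then $\x\in T$, as the component is a cone. Differentiating
$\nabla F=\bm0$ gives $T\subset\ker H(\x)$, whence $\Phi(T,T,T)=0$ by
Lemma~\ref{lem:tangent}. Extend $\x$ to a basis of $T$ and then to a basis of
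$\Qbar^m$. Give weight $-4$ to $\x$, weight $-1$ to the other basis vectors of
$T$, and weight $2$ to the rest. Lemma~\ref{lem:weights} applies, and yields
$-4-(s-1)+2(m-s)\ge0$.
\end{proof}

For the rest of the paper $F$ is anisotropic in ten variables. In particular
$\dim\Sing F\le5$. For a subspace $U$ put
\[
I_U=\{(\x,\y)\in\A^{10}\times U:\Phi(\x,\y,U)=0\}.
\]
We write $I$ for $I_U$ when $U=\Qbar^{10}$, so that $I$ is defined by
$H(\x)\y=\bm0$. The first assertion below is also used, for systems of forms, by
Dietmann and Wooley \cite[Lemma~5.2]{DW}.

\begin{lemma}\label{lem:13}
If $T,L$ are subspaces with $\Phi(T,L,L)=0$, then $\dim T+\dim L\le13$.
Moreover $\dim I_U\le13$ for every subspace $U$.
\end{lemma}

\begin{proof}
Let $t,l,a$ be the dimensions of $T$, $L$ and $T\cap L$. Give weight $-2$ to a
basis of $T\cap L$. Extend it to a basis of $L$ by vectors of weight $0$, and to
a basis of $T$ by vectors of weight $1$. Complete these to a basis of
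$\Qbar^{10}$ by vectors of weight $4$. A triple of negative weight lies, in some
order, in $(T\cap L)\times L\times(T+L)$, where $\Phi$ vanishes. Hence the total
weight
\begin{equation}\label{eq:total}
-2a+(t-a)+4(10-t-l+a)=40-3(t+l)-(l-a)
\end{equation}
is nonnegative, and $t+l\le13$.

Now let $J$ be a component of $I_U$, let $Z$ be the closure of its first
projection, and let $\x\in Z$ be general. Then
$\dim J\le\dim T_{\x}Z+\dim U_{\x}$, which is at most $13$ by
Lemma~\ref{lem:tangent}.
\end{proof}

\begin{lemma}\label{lem:rank}
For $\kappa\ge1$, the locus in $\A^{10}$ on which $\dim\ker H(\x)\ge\kappa$ has
codimension at least $\max\{1,\kappa-2\}$. For $\kappa=10$ it is $\{\bm0\}$.
\end{lemma}

\begin{proof}
The locus $H(\x)=0$ is a rational subspace on which $F$ vanishes, so it is zero.
By Lemma~\ref{lem:tangent} with $Z=\A^{10}$, the same is true of $\ker H(\x)$ for
general $\x\in\QQ^{10}$. Thus $\det H\ne0$, and it remains to show that
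$\dim I\le12$.

Suppose that $J$ is a component of $I$ of dimension $13$, with general point
$(\x,\y)$. Let $Z$ be as in the last proof, and take $T=T_{\x}Z$ and
$L=\ker H(\x)$. Then $t+l=13$, so the total weight \eqref{eq:total} is
$1-(l-a)$. Also $\x\in T$, since $Z$ is a cone. If $\x\in L$ then
$Z\subset\Sing F$, which gives $t\le5$ and $l\le a+1\le6$, a contradiction. We may
therefore take $\x$ to be one of the basis vectors of weight $1$.

Since $\Phi(\x,L,\Qbar^{10})=0$, Lemma~\ref{lem:weights} still applies if the
weight of $\x$ is lowered to $0$. This forces $l=a$. Hence $L\subset T$, so
$\Phi(L,L,L)=0$ and $F(\y)=0$. As $I$ is symmetric in $\x$ and $\y$, we also have
$F(\x)=0$. Thus $F$ vanishes on $Z$, and $\Phi(\x,\x,T)=0$. But now
Lemma~\ref{lem:weights} applies with the weight of $\x$ lowered to $-2$, although
the total weight is then $-2$.
\end{proof}

\begin{lemma}\label{lem:local}
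Over each completion of $\QQ$ there is a zero $\x$ of $F$ with
$\nabla F(\x)\ne\bm0$ and $\rank H(\x)\ge7$.
\end{lemma}

\begin{proof}
There is a nontrivial zero, by \cite{Dem,Lew} over $\QQ_p$ and because the degree
is odd over $\RR$. If it is singular, move it to $(1,0,\dots,0)$. Then
$F=x_1F_2+F_3$ for forms $F_2,F_3$ in the other variables, and $F_2\ne0$ since the
Hessian at this point is nonzero. Solving for $x_1$ at a point with $F_2\ne0$
gives a nonsingular zero. The nearby zeros form an analytic manifold of
dimension $9$. This cannot lie in the locus $\rank H\le6$, which has dimension at
most $8$ by Lemma~\ref{lem:rank}.
\end{proof}

\section{Pointwise bounds for primes and their squares}\label{sec:pointwise}

By homogeneity $S_q(u\bv)=S_q(\bv)$ when $\gcd(u,q)=1$, and so $S_q(\bv)$ is
multiplicative in $q$. This section is devoted to the following stratification
result, which is in the spirit of Fouvry and Katz \cite{FK}.

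\begin{prop}\label{prop:strata}
There is a partition of $\A^{10}_\QQ$ into finitely many irreducible cones $Z$,
called strata, with the following property. If $p$ is large, $k\in\{1,2\}$ and
$\bv\in\ZZ^{10}$ reduces to a point of $Z(\FF_p)$, then
\begin{align}
S_{p^k}(\bv)&\ll p^{k(19/2-(\dim Z)/3)},\label{eq:all}\\
S_{p^k}(\bv)&\ll p^{k(53/6-(\dim Z)/3)}\qquad\text{if }Z(\QQ)\ne\emptyset.
\label{eq:rational}
\end{align}
\end{prop}

\subsection{Gauss sums}

If $g$ is an integral polynomial of degree at most two in ten variables, with
Hessian matrix $M$, then squaring and differencing gives
\begin{equation}\label{eq:gauss}
\Big|\sum_{\z\bmod q}e_q(g(\z))\Big|
\le q^5\,\#\{\bu\bmod q:M\bu\equiv\bm0\bmod q\}^{1/2}.
\end{equation}
Let $N_q(\y)$ be the number of $\bu\bmod q$ with $H(\y)\bu\equiv\bm0\bmod q$, and
let $\EE$ denote the mean value of a periodic function of $\y\in\ZZ^{10}$. Let $p$
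be large. By Lemma~\ref{lem:rank}, the proportion of $\y$ with
$N_p(\y)=p^\kappa$ is $O(p^{-\max\{1,\kappa-2\}})$ for $1\le\kappa\le9$, and
$O(p^{-10})$ for $\kappa=10$. Hence
\begin{equation}\label{eq:moments}
\EE N_p^s\ll p^{3s-1}\quad(1/3\le s\le1),\qquad \EE N_p^{7/6}\ll p^{7/2},
\end{equation}
the worst cases being $\kappa=3$ and $\kappa=9$ respectively.

\subsection{The general point of a cone}\label{sec:strata}

Let $Z\subset\A^{10}_\QQ\setminus\{\bm0\}$ be a smooth irreducible cone of
codimension $m$. For a geometric point $\bv$ of $Z$ put
\[
M_{\bv}=(T_{\bv}Z)^\perp,\qquad
\Sigma_{\bv}=\{\x\in M_{\bv}:\nabla F(\x)\text{ is a multiple of }\bv\},
\]
where the multiple may be zero. Thus $\dim M_{\bv}=m$, and $\bv$ is orthogonal to
$M_{\bv}$. To \emph{shrink} $Z$ is to replace it by a dense open subcone. After
shrinking, $j=\dim\Sigma_{\bv}$ is independent of $\bv$.

\begin{lemma}\label{lem:depth}
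We have $3j\le2m+4$. If $Z(\QQ)\ne\emptyset$ then $3j\le2m$.
\end{lemma}

\begin{proof}
Clearly $j\le m$, which gives the first bound when $m\le4$. If $j=m$ then
$\Sigma_{\bv}=M_{\bv}$, so $\Phi(\bv^\perp,M_{\bv},M_{\bv})=0$ by polarisation,
and $m\le4$ by Lemma~\ref{lem:13}. Hence $j\le m-1$ for $m\ge5$, which settles
$5\le m\le7$. Finally, $\Sing F$ is cut out by one homogeneous equation from the
closed cone on which $\nabla F$ is a multiple of $\bv$. Thus $j\le6$, which
settles $m\ge7$.

If $\bv$ is rational then so is $M_{\bv}$, and $F|_{M_{\bv}}$ is an anisotropic
form in $m$ variables. Its singular locus contains $\Sigma_{\bv}$, because $\bv$
is orthogonal to $M_{\bv}$. Now apply Lemma~\ref{lem:sing}.
\end{proof}

Fix a prime $\ell$. Besides the finiteness and proper base change theorems and the
Lefschetz trace formula, we need three facts about $\ell$-adic cohomology.
\begin{enumerate}
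\item \emph{Relative purity} \cite[XVI, \S3]{SGA4}. If $i:Y\to V$ is the
inclusion of a relative divisor, with $Y$ and $V$ smooth over a possibly singular
$\QQ$-variety, then the class of $Y$ gives an isomorphism
$\QQ_\ell(-1)[-2]\to Ri^!\QQ_\ell$.
\item \emph{Artin's theorem} \cite[XIV, \S3]{SGA4}. If $u:U\to V$ is an affine
morphism of varieties over an algebraically closed field, then the support of
$R^bu_*\QQ_\ell$ has dimension at most $\dim U-b$. In particular
$H^b(U,\QQ_\ell)=0$ for $U$ affine and $b>\dim U$.
\item \emph{Deligne's theorem} \cite[Th\'eor\`eme 3.3.1]{Del}. The eigenvalues of
Frobenius on $H^a$ of a projective scheme over $\FF_p$ have absolute value at
most $p^{a/2}$.
\end{enumerate}
The count of cohomological degrees in the next proof follows Raskin and Smith
\cite[\S3]{RS}. They use singular support to locate the failure of purity. At the
generic point of $Z$ we can use (1) instead.

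\begin{lemma}\label{lem:prime}
After shrinking $Z$, we have $S_p(\bv)\ll p^{(11+j)/2}$ for all large $p$ and all
$\bv\in Z(\FF_p)$.
\end{lemma}

\begin{proof}
Let $X\subset\PP^9$ be the hypersurface $F=0$, and let $X_{\bv}$ be its section
by the hyperplane $\bv\cdot\x=0$. Summing first over $a$, and then along lines
through the origin, gives
\begin{equation}\label{eq:count}
S_p(\bv)=p\big(1+p\,\#X_{\bv}(\FF_p)-\#X(\FF_p)\big).
\end{equation}
Let $\PP Z$ be the projectivisation of $Z$, and let
$i:\mathcal Y\to X\times\PP Z$ be the inclusion of the locus $\bv\cdot\x=0$. Its
class gives a morphism $\QQ_\ell(-1)[-2]\to Ri^!\QQ_\ell$, with mapping cone
$\mathcal C$, say. Composing with $i_*Ri^!\QQ_\ell\to\QQ_\ell$ and pushing
forward to $\PP Z$, we obtain morphisms of constructible sheaves whose geometric
stalks are maps
\begin{equation}\label{eq:gysin}
H^{a-2}(X_{\bv},\QQ_\ell)(-1)\longrightarrow H^a(X,\QQ_\ell).
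\end{equation}
These morphisms exist equally on an integral model of $\PP Z$ over $\ZZ[1/\ell]$.

We claim that \eqref{eq:gysin} is an isomorphism at the generic point of $\PP Z$
when $a>9+j$. Granting this, constructibility shows that it is an isomorphism on
a dense open subset of the model, and that all the stalks have bounded
dimension. After shrinking $Z$, the terms with $a>9+j$ therefore cancel when the
trace formula is applied to \eqref{eq:count} for large $p$. By (3) the remaining
terms contribute $O(p\cdot p^{(9+j)/2})$, as required.

To prove the claim, consider a geometric point $([\x],[\bv])$ of $\mathcal Y$
with $\x\notin\Sigma_{\bv}$. There are two possibilities. If $\nabla F(\x)$ and
$\bv$ are linearly independent, then near this point $\mathcal Y$ is a smooth
relative divisor in $X\times\PP Z$, and the latter is smooth over $\PP Z$. If
$\x\notin M_{\bv}$, then the equation $\bv\cdot\x=0$ has nonzero differential
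along $Z$, and the same statements hold over the base $X$. In either case
$\mathcal C$ vanishes at the point, by (1).

Now pass to the fibre over a geometric generic point $[\bv]$ of $\PP Z$. This is
a limit of \'etale base changes, so it commutes with $Ri^!$. We have shown that
$\mathcal C$ is supported on the projectivisation of $\Sigma_{\bv}$, which has
dimension $j-1$ and is empty if $j=0$. Let $u:X\setminus X_{\bv}\to X$ be the
inclusion. For $b\ge2$ the sheaf $\mathcal H^b\mathcal C$ is a quotient of
$R^bi^!\QQ_\ell=i^*R^{b-1}u_*\QQ_\ell$, so by (2) its support has dimension at most
$9-b$. This bound is trivial for $b\le1$. A sheaf has no cohomology beyond twice
the dimension of its support, and hence
\[
H^c(X_{\bv},\mathcal H^b\mathcal C)=0\qquad\text{for }c>(j-1)+(9-b).
\]
Thus $H^a(X_{\bv},\mathcal C)=0$ for $a>8+j$. It follows that
$H^{a-2}(X_{\bv},\QQ_\ell)(-1)\to H^a_{X_{\bv}}(X,\QQ_\ell)$ is an isomorphism for
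$a>9+j$. Since $X\setminus X_{\bv}$ is affine of dimension $8$, the map
$H^a_{X_{\bv}}(X,\QQ_\ell)\to H^a(X,\QQ_\ell)$ is an isomorphism for $a>9$. The
claim follows.
\end{proof}

\begin{lemma}\label{lem:square}
After shrinking $Z$, we have $S_{p^2}(\bv)\ll p^{11+j}$ whenever $p$ is large and
$\bv$ reduces to a point of $Z(\FF_p)$.
\end{lemma}

\begin{proof}
For any $\bv\in\ZZ^{10}$, summing over the lifts of $a$ and $\x$ from modulus $p$
to modulus $p^2$ gives
\begin{equation}\label{eq:square}
|S_{p^2}(\bv)|\le p^{11}\#\{(a,\x)\in\FF_p^*\times\FF_p^{10}:
F(\x)=0,\ a\nabla F(\x)+\bv=\bm0\}.
\end{equation}
Let $C\subset\mathbb G_m\times\A^{10}\times Z$ be the reduced $\QQ$-variety defined
by these equations. After shrinking $Z$, every component of $C$ dominates $Z$. On
$C$ we have $\bv\cdot\x=-3aF(\x)=0$ and $\bv\cdot\mathrm d\x=-a\,\mathrm dF=0$,
whence $\x\cdot\mathrm d\bv=0$. By generic smoothness, $\x\in M_{\bv}$ at a general
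point of each component. This is a closed condition, so it holds on all of $C$.
As $a$ is determined by $\x$ and $\bv$, the fibre of $C$ over $\bv$ injects into
$\Sigma_{\bv}$. The cardinality in \eqref{eq:square} is therefore $O(p^j)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:strata}]
By Noetherian induction, $\A^{10}_\QQ\setminus\{\bm0\}$ is a finite disjoint union
of cones satisfying Lemmas~\ref{lem:prime} and~\ref{lem:square}. On each of them
$S_{p^k}(\bv)\ll p^{k(11+j)/2}$, and Lemma~\ref{lem:depth} gives \eqref{eq:all} and
\eqref{eq:rational}, since $m=10-\dim Z$.

The last stratum is $\{\bm0\}$. Here \eqref{eq:square} and $\dim\Sing F\le5$ give
$S_{p^2}(\bv)\ll p^{17}$. Also, for $p\nmid a$, differencing once and using
\eqref{eq:gauss} and \eqref{eq:moments} gives
\[
\Big|\sum_{\x\bmod p}e_p(aF(\x))\Big|^2\le p^5\sum_{\bh\bmod p}N_p(\bh)^{1/2}
\ll p^{31/2}.
\]
Thus $S_p(\bm0)\ll p^{35/4}$. Both $17/2$ and $35/4$ are less than $53/6$.
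\end{proof}

\section{A geometric sieve for cube-free moduli}\label{sec:cubefree}

For $1\le i\le10$ let $Y_i$ be the closure of the union of the strata of dimension
less than $i$. In general coordinates $Y_i$ meets the space $v_1=\dots=v_{i-1}=0$
only at the origin. Since $\mathrm{SL}_{10}(\ZZ)$ is Zariski dense in
$\mathrm{SL}_{10}$, we can arrange this for all $i$ by a unimodular substitution
in $F$. Then $v_i$ is integral over $\QQ[v_1,\dots,v_{i-1}]$ on $Y_i$. So we may fix
polynomials
\[
G_i\in\ZZ[v_1,\dots,v_i]\qquad(1\le i\le10)
\]
such that $G_i$ vanishes on all strata of dimension less than $i$, and the leading
coefficient of $G_i$ as a polynomial in $v_i$ is a nonzero constant. These
properties persist modulo large primes.

\begin{defin}
A set $\Gamma\subset\ZZ^{10}$ has \emph{spacing} $(m_1,\dots,m_{10})$ if, for each
$i$, any two elements of $\Gamma$ with the same first $i-1$ coordinates have
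$i$th coordinates that are congruent modulo $m_i$.
\end{defin}

\begin{prop}\label{prop:sieve}
Let $1\le D\le B$. Suppose that $\Gamma\subset\ZZ^{10}\cap[-B,B]^{10}$ has spacing
$(m_1,\dots,m_{10})$ and lies in a cube of side $L$. Then
\[
\sum_{\bv\in\Gamma}\ \sideset{}{'}\sum_{d\le D}|S_d(\bv)|
\ll B^\ve D^{59/6}\prod_{i=1}^{10}\Big(1+\frac{L}{m_iD^{1/3}}\Big),
\]
where $d$ runs over cube-free integers composed of large primes not dividing
$m_1\cdots m_{10}$.
\end{prop}

\begin{proof}
We first bound the inner sum. Let $\bv$ lie in the stratum $Z$, of dimension
$\delta$, and let $\delta_p$ be the dimension of the stratum containing
$\bv\bmod p$. From a fixed finite set of integral equations for
$\overline Z\setminus Z$, choose one that takes a nonzero value $\Delta$ at $\bv$.
Then $\Delta\ll B^{O(1)}$, and $\bv$ reduces into $Z(\FF_p)$ for all large
$p\nmid\Delta$.

Write $d=d_1d_2$, where $d_1\mid\Delta^2$ and $\gcd(d_2,\Delta)=1$. We apply
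\eqref{eq:all} to the primes dividing $d_1$. Since $\bv\in Z(\QQ)$, we may apply
\eqref{eq:rational} to the primes dividing $d_2$, and then sum over $d_2\le D/d_1$.
There are $O(B^\ve)$ choices for $d_1$, so for one of them
\begin{align*}
\sideset{}{'}\sum_{d\le D}|S_d(\bv)|
&\ll B^\ve(D/d_1)^{59/6-\delta/3}\prod_{p^k\parallel d_1}p^{k(19/2-\delta_p/3)}\\
&=B^\ve D^{59/6-\delta/3}\prod_{p^k\parallel d_1}p^{k(\delta-1-\delta_p)/3}.
\end{align*}
For $0\le i\le10$ let $g_i$ be the product of the primes $p\mid d_1$ with
$\delta_p<i$. Thus $g_0=1$, and $g_i\mid G_h(\bv)$ whenever $h\ge i\ge1$. The last
product is at most
\[
\prod_{0\le i<\delta}\ \prod_{\substack{p^k\parallel d_1\\ \delta_p<i}}p^{k/3}
\le\prod_{0\le i<\delta}\min\{g_i,D^{1/3}\}.
\]
Let $K=\{i:G_i(\bv)\ne0\}$, which is a subset of $\{1,\dots,\delta\}$. For $i\in K$
let $i^-$ be the predecessor of $i$ in $K\cup\{0\}$. The numbers $i^-$ are distinct
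and less than $\delta$, whence
\begin{equation}\label{eq:weight}
\sideset{}{'}\sum_{d\le D}|S_d(\bv)|
\ll B^\ve D^{59/6}\prod_{i\in K}\min\Big\{1,\frac{g_{i^-}}{D^{1/3}}\Big\}.
\end{equation}

Now fix $K$, and sum the product in \eqref{eq:weight} over all possible $\bv$ and
$(g_i)_{i\in K}$. We choose $v_1,\dots,v_{10}$ in turn, and for $i\in K$ we choose
$g_i$ immediately after $v_i$. If $i\notin K$, the equation
$G_i(v_1,\dots,v_i)=0$ leaves $O(1)$ values of $v_i$. If $i\in K$, then the
square-free integer $g=g_{i^-}$ is already known, and $g\mid G_i(v_1,\dots,v_i)$
confines $v_i$ to $O(B^\ve)$ classes modulo $g$. Also $v_i$ lies in a single class
modulo $m_i$, and $\gcd(g,m_i)=1$. The number of choices for $v_i$, multiplied by
the factor with index $i$ in \eqref{eq:weight}, is therefore
\[
\ll B^\ve\Big(1+\frac L{m_ig}\Big)\min\Big\{1,\frac g{D^{1/3}}\Big\}
\le B^\ve\Big(1+\frac L{m_iD^{1/3}}\Big).
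\]
After this there are $O(B^\ve)$ choices for $g_i$, since it divides the nonzero
integer $G_i(v_1,\dots,v_i)$. We multiply these bounds, sum over $K$ and redefine
$\ve$.
\end{proof}

\section{Cubefull moduli and small primes}\label{sec:cubefull}

For an integral cubic polynomial $f$, define $S^f_q(\bv)$ by replacing $F$ with $f$
in $S_q(\bv)$. The following notion is tailored to Proposition~\ref{prop:sieve}.

\begin{defin}
A \emph{majorant} for $S^f_r$ is a finite sum $\Psi=\sum_\Gamma c_\Gamma\bm1_\Gamma$,
with $c_\Gamma\ge0$, such that $|S^f_r(u\bv)|\le\Psi(\bv)$ for all
$\bv\in\ZZ^{10}$ and all $u$ coprime to $r$. Each set $\Gamma$ is to have a spacing
$(m_{\Gamma,i})$ made up of divisors of $r$. The \emph{cost} of the majorant is
\[
\sum_\Gamma c_\Gamma\prod_{i=1}^{10}\max\{1,r^{1/3}/m_{\Gamma,i}\}.
\]
\end{defin}

\subsection{Hensel lifting}

We start with the usual stationary phase bound. For $r=p^k$ with $k\ge2$ we write
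\[
r=A^2T,\qquad A=p^{\lceil k/3\rceil},\qquad T=p^t,
\]
so that $T\mid A$. Let $N^f_T$ be defined like $N_T$, using the Hessian $H_f$ of $f$.

\begin{lemma}\label{lem:phase}
If $p\nmid u$ then
\[
|S^f_r(u\bv)|\le r^5\sum_{a\in(\ZZ/r\ZZ)^*}\
\sum_{\substack{\y\bmod A\\ a\nabla f(\y)\equiv\bv\bmod A}}N^f_T(\y)^{1/2}.
\]
\end{lemma}

\begin{proof}
Replace $a$ by $-ua$ and write $\x=\y+A\z$, with $\z$ running modulo $AT$. Since
$r\mid A^3$, the part of the phase that depends on $\z$ is
\[
uA(\bv-a\nabla f(\y))\cdot\z-\tfrac12uaA^2\z^tH_f(\y)\z\pmod r.
\]
Translating $\z$ by multiples of $T$ shows that the sum over $\z$ vanishes unless
$a\nabla f(\y)\equiv\bv\bmod A$. In that case \eqref{eq:gauss} bounds it by
$A^{10}T^5N^f_T(\y)^{1/2}$.
\end{proof}

The next result is the reason for bounding $\dim I_U$ for every subspace $U$.

\begin{lemma}\label{lem:lift}
There is a constant $C\ge1$ such that, for all large $p$, all $h\ge1$ and all
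$\y\in\ZZ^{10}$,
\[
\sum_{\z\bmod p}N_{p^{h+1}}(\y+p^h\z)\le Cp^{13}N_{p^h}(\y).
\]
\end{lemma}

\begin{proof}
Let $U\subset\FF_p^{10}$ be the reduction of the kernel of $H(\y)$ modulo $p^h$, and
let $U(\z)\subset U$ be the reduction of the kernel of $H(\y+p^h\z)$ modulo
$p^{h+1}$. The elements of the second kernel that are divisible by $p$ are the
vectors $p\bu$ with $\bu$ in the first kernel. Hence
\[
N_{p^{h+1}}(\y+p^h\z)=N_{p^h}(\y)\,\#U(\z).
\]
Suppose that $H(\y+p^h\z)\bw\equiv\bm0\bmod p^{h+1}$ and
$H(\y)\bu\equiv\bm0\bmod p^h$. Take the scalar product of the first congruence
with $\bu$ and divide by $p^h$, to get
\[
\Phi(\z,\bw,\bu)\equiv-\bw\cdot p^{-h}H(\y)\bu\pmod p.
\]
The right-hand side is independent of $\z$, and depends on $\bw$ only modulo $p$.
So for fixed $\bw\in U$, the vectors $\z$ with $\bw\in U(\z)$ lie in one coset of
$\{\z:\Phi(\z,\bw,U)=0\}$. It follows that $\sum_{\z}\#U(\z)\le\#I_U(\FF_p)$. This
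is $O(p^{13})$ uniformly in $U$, by Lemma~\ref{lem:13} applied to the family of
varieties $I_U$ over each Grassmannian.
\end{proof}

\subsection{Large primes}

\begin{prop}\label{prop:cubefull}
If $p$ is large and $r=p^k$ with $k\ge3$, then $S_r$ has a majorant of cost at most
$p^{-1}r^{10-1/50}$.
\end{prop}

\begin{proof}
Write $k=3b+\nu$ with $0\le\nu\le2$. We claim that the right-hand side in
Lemma~\ref{lem:phase}, with $f=F$, is a majorant of cost at most
\begin{equation}\label{eq:cost}
r^{28/3}\,\EE\big(N_T^{1/2}N_p^\sigma\big),
\qquad\text{where $\sigma=0,\tfrac23,\tfrac13$ for $\nu=0,1,2$.}
\end{equation}
If $\nu=0$ this is clear, since $A=r^{1/3}$ and a class modulo $A$ has spacing
$(A,\dots,A)$.

If $\nu\ne0$ then $A=p^{b+1}$ and $T\mid p^b$. Write $\y=\y_0+p^b\z$, with $\y_0$
running modulo $p^b$ and $\z$ modulo $p$. Then $N_T(\y)=N_T(\y_0)$ and
\[
\nabla F(\y)\equiv\nabla F(\y_0)+p^bH(\y_0)\z\pmod A.
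\]
The sum over $\z$ is therefore $N_T(\y_0)^{1/2}N_p(\y_0)\bm1_\Gamma(\bv)$, where
$\Gamma$ is a coset of $p^b(H(\y_0)\ZZ^{10}+p\ZZ^{10})$. Let $\rho$ be the rank of
$H(\y_0)$ modulo $p$. An echelon basis for its image shows that $\Gamma$ has a
spacing with $\rho$ entries equal to $p^b$ and the others equal to $p^{b+1}$. For
this spacing
\[
\prod_i\max\{1,r^{1/3}/m_i\}=p^{\nu\rho/3}=p^{10\nu/3}N_p(\y_0)^{-\nu/3}.
\]
Summing over $a$ and $\y_0$ gives \eqref{eq:cost}.

Let $E$ be the mean value in \eqref{eq:cost}. If $k=4$ then $T=1$, and $E\ll p$ by
\eqref{eq:moments}. Otherwise $t\ge1$. By Lemma~\ref{lem:lift}, the mean of $N_T$
over the class of $\y$ modulo $p$ is at most $(Cp^3)^{t-1}N_p(\y)$. Cauchy's
inequality within each class gives
\[
E\le(Cp^3)^{(t-1)/2}\,\EE N_p^{1/2+\sigma}.
\]
Inserting \eqref{eq:moments}, we obtain the following bounds, up to a factor
$O(C^k)$.
\[
\begin{array}{c|cccc}
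k&3b&3b+2&4&3b+1\ge7\\ \hline
t&b&b&0&b-1\\
E&p^{k/2-1}&p^{k/2-1}&p^{k/2-1}&p^{k/2}
\end{array}
\]
In every case $E\ll C^kp^{9k/14-1}$. Since $28/3+9/14=10-1/42$, the cost is
$O(C^kp^{-1}r^{10-1/42})$. For large $p$ the constants are absorbed on replacing
$1/42$ with $1/50$.
\end{proof}

\subsection{Localisation at small primes}

Only finitely many primes have now been excluded as not large. Following
\cite[\S8]{BBGW}, we deal with them by a congruence condition. For each such $p$,
take a zero $\bm\xi_p\in\ZZ_p^{10}$ as in Lemma~\ref{lem:local}. Choose $h_p\ge1$ so
that some $7\times7$ minor of $H$ has constant finite valuation on
$\bm\xi_p+p^{h_p}\ZZ_p^{10}$. Put $W=\prod p^{h_p}$, choose $\bm\xi\in\ZZ^{10}$
congruent to each $\bm\xi_p$ modulo $p^{h_p}$, and from now on let
\[
f(\x)=F(\bm\xi+W\x).
\]
By Lemma~\ref{lem:local}, $f$ has a nonsingular zero in $\ZZ_p^{10}$ for every prime
$p$. If $\gcd(q,uW)=1$, an affine change of variables shows that
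\begin{equation}\label{eq:same}
|S^f_q(u\bv)|=|S_q(\bv)|.
\end{equation}

\begin{lemma}\label{lem:small}
If $p\mid W$ and $r=p^k$, then $S^f_r$ has a majorant of cost $O(r^{59/6})$.
\end{lemma}

\begin{proof}
For $k=1$ take the constant function $p^{11}$. Let $k\ge2$. The matrix
$H_f(\y)=W^2H(\bm\xi+W\y)$ has a $7\times7$ minor of bounded valuation, so that
$N^f_T(\y)\ll T^3\le r$. Since $r^{1/3}\le A\ll r^{1/3}$, the majorant in
Lemma~\ref{lem:phase} has cost $\ll r^6A^{10}r^{1/2}\ll r^{59/6}$.
\end{proof}

\section{Averaging over all moduli}\label{sec:mixed}

Put $\gamma=1/100$.

\begin{prop}\label{prop:average}
Let $1\le R\le B$, and let $\mathcal B\subset[-B,B]^{10}$ be a cube of side
$R^{1/3}$. Then
\[
\sum_{q\le R}\ \sum_{\bv\in\mathcal B\cap\ZZ^{10}}|S^f_q(\bv)|
\ll B^\ve R^{10-\gamma}.
\]
\end{prop}

\begin{proof}
Write $q=dr$, where $r$ is the product of the prime powers $p^k\parallel q$ for
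which $p\mid W$ or $k\ge3$. For coprime $q_1,q_2$ the Chinese remainder theorem
gives
\[
S^f_{q_1q_2}(\bv)=S^f_{q_1}(\overline{q_2}\bv)\,S^f_{q_2}(\overline{q_1}\bv),
\]
where the bars denote inverses. Coprime spacings multiply when sets are
intersected, and $\max\{1,xy\}\le\max\{1,x\}\max\{1,y\}$. So the product of the
majorants from Proposition~\ref{prop:cubefull} and Lemma~\ref{lem:small} is a
majorant $\Psi_r$ for $S^f_r$, whose cost $c(r)$ is at most the product of their
costs. Hence
\[
\sum_r\frac{c(r)}{r^{10-\gamma}}
\ll\prod_{p\nmid W}\Big(1+\sum_{k\ge3}p^{-1-k/100}\Big)\ll1.
\]
By \eqref{eq:same} we have $|S^f_{dr}(\bv)|\le|S_d(\bv)|\Psi_r(\bv)$. Apply
Proposition~\ref{prop:sieve} to $\Gamma\cap\mathcal B$ for each set $\Gamma$ in
$\Psi_r$, with $D=R/r$ and $L=R^{1/3}$. As $L/D^{1/3}=r^{1/3}$, the sum to be
estimated is
\[
\ll B^\ve\sum_{r\le R}(R/r)^{59/6}c(r)
\le B^\ve R^{10-\gamma}\sum_r\frac{c(r)}{r^{10-\gamma}}
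\ll B^\ve R^{10-\gamma}.\qedhere
\]
\end{proof}

\section{The circle method}\label{sec:circle}

Let $\x_0$ be a real zero as in Lemma~\ref{lem:local}. Fix a smooth function
$w\ge0$ with $w(\x_0)>0$, supported in a small closed ball about $\x_0$. We require
that the ball avoids the origin, that $F$ is part of a coordinate system on it, and
that some $7\times7$ minor of $H$ does not vanish on it. We shall show that
\[
N(P)=\sum_{\substack{\x\in\ZZ^{10}\\ f(\x)=0}}w\Big(\frac{\bm\xi+W\x}P\Big)
\]
tends to infinity with $P$, although anisotropy forces it to be zero. The integrals
that arise are
\[
J(t,\bm\beta)=\int_{\RR^{10}}w(\x)e(tF(\x)-\bm\beta\cdot\x)\dd\x,
\]
and we estimate them by a real analogue of Lemma~\ref{lem:phase}.

\begin{lemma}\label{lem:integral}
For each $\lambda\ge1$ there is a set $\mathcal X_\lambda$ of $O(\lambda^{10/3})$
points in the support of $w$ such that, whenever $1+|t|\asymp\lambda$ and $N\ge4$,
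\[
J(t,\bm\beta)\ll\lambda^{-10/3-7/6}\sum_{\y\in\mathcal X_\lambda}
\big(1+\lambda^{-2/3}|\bm\beta-t\nabla F(\y)|\big)^{-N}.
\]
\end{lemma}

\begin{proof}
Split $w$ into $O(\lambda^{10/3})$ pieces by a smooth partition of unity at scale
$\lambda^{-1/3}$, and pick a point $\y$ in the support of each nonzero piece.
Substitute $\x=\y+\lambda^{-1/3}\z$. Up to a factor of modulus one, the piece
contributes
\[
\lambda^{-10/3}\int\psi(\z)\,e\big(\tfrac12\mu\,\z^tH(\y)\z+\bu\cdot\z\big)\dd\z,
\qquad\mu=\frac t{\lambda^{2/3}},\quad
\bu=\frac{t\nabla F(\y)-\bm\beta}{\lambda^{1/3}}.
\]
Here $\psi$ includes the factor $e(tF(\z)/\lambda)$. Its support and each of its
derivatives are uniformly bounded, and $1+|\mu|\asymp\lambda^{1/3}$. By differencing
and integration by parts, the squared modulus of the integral is
\[
\ll\int_{|\bh|\ll1}(1+|\mu H(\y)\bh|)^{-8}\dd\bh\ll(1+|\mu|)^{-7},
\]
since a $7\times7$ minor of $H(\y)$ is bounded away from zero. So the integral is
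$O(\lambda^{-7/6})$. If $|\bu|$ exceeds a sufficiently big multiple of
$\lambda^{1/3}$, integration by parts shows that it is
$\ll|\bu|^{-N}\le\lambda^{-7/6}(\lambda^{-1/3}|\bu|)^{-N}$.
\end{proof}

We use the $\delta$-method of Duke, Friedlander and Iwaniec \cite{DFI} and
Heath-Brown \cite{HB96}, in the form given by Marmon and Vishe
\cite[Proposition~1.2 and Lemma~2.2]{MV}.

\begin{prop}\label{prop:delta}
Let $Q\ge1$ and $\eta>0$. There are smooth functions $p_q$, with $p_q(\theta)\ll1$
and $p_q(\theta)=1+O((1+Q^2|\theta|)^4q/Q)$, such that for all $x\in\ZZ$ and $N\ge1$,
\[
\bm1_{x=0}=\sum_{q\le Q}\ \sum_{a\in(\ZZ/q\ZZ)^*}\int_{|\theta|<(qQ)^{-1+\eta}}
p_q(\theta)e\big((a/q+\theta)x\big)\dd\theta+O_{N,\eta}(Q^{-N\eta}).
\]
\end{prop}

Take $Q=P^{3/2}$ and $\eta=10^{-4}$. We insert this identity in $N(P)$, apply Poisson
summation in the classes modulo $q$, and put $\theta=t/P^3$. The result is
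\begin{equation}\label{eq:poisson}
\frac{W^{10}N(P)}{P^7}=\sum_{q\le Q}\sum_{\bv\in\ZZ^{10}}
\frac{S^f_q(\bv)e_{qW}(\bv\cdot\bm\xi)}{q^{10}}
\int p_q\Big(\frac t{P^3}\Big)J\Big(t,\frac{P\bv}{qW}\Big)\dd t+o(1),
\end{equation}
where the integral is over $|t|<Q^2(qQ)^{-1+\eta}$.

\begin{lemma}\label{lem:mainterm}
The contribution to \eqref{eq:poisson} from $\bv=\bm0$ tends to a positive limit as
$P\to\infty$.
\end{lemma}

\begin{proof}
Proposition~\ref{prop:average} gives
$\sum_{q\le R}|S^f_q(\bm0)|\ll R^{10-\gamma+\ve}$, and Lemma~\ref{lem:integral} gives
$J(t,\bm0)\ll(1+|t|)^{-7/6}$. For fixed $q$ and $t$ we have $p_q(t/P^3)\to1$. By
dominated convergence the limit is $\mathfrak S\mathfrak J$, where
\[
\mathfrak S=\sum_{q\ge1}q^{-10}S^f_q(\bm0),\qquad
\mathfrak J=\int_\RR J(t,\bm0)\dd t.
\]
Taking $F$ as a coordinate and using Fourier inversion, we see that $\mathfrak J$ is
the integral of $w$ against a positive density on $F=0$. So $\mathfrak J>0$. The
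series $\mathfrak S$ is an absolutely convergent Euler product, with factors
\[
\lim_{h\to\infty}p^{-9h}\#\{\x\bmod p^h:f(\x)\equiv0\bmod p^h\}.
\]
These are positive by Hensel's lemma, because $f$ has a nonsingular zero in each
$\ZZ_p^{10}$. So $\mathfrak S>0$.
\end{proof}

\begin{lemma}\label{lem:error}
The contribution to \eqref{eq:poisson} from $\bv\ne\bm0$ tends to zero as
$P\to\infty$.
\end{lemma}

\begin{proof}
Put $t=\tau/q$, and let $R$ run over the powers of two in $[1,2Q)$. The contribution
is $\ll\sum_R\int_{|\tau|\le Q^{1+2\eta}}E(R,\tau)\dd\tau$, where
\[
E(R,\tau)=R^{-11}\sum_{R/2<q\le R}\ \sum_{\bv\ne\bm0}|S^f_q(\bv)|\,
\Big|J\Big(\frac\tau q,\frac{P\bv}{qW}\Big)\Big|.
\]
Let $\lambda=1+|\tau|/R$, $L=R\lambda^{2/3}/P$ and $\bv_{\y}=W\tau\nabla F(\y)/P$.
None of these depends on $q$, and Lemma~\ref{lem:integral} gives
\[
J\Big(\frac\tau q,\frac{P\bv}{qW}\Big)
\ll\lambda^{-10/3-7/6}\sum_{\y\in\mathcal X_\lambda}
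\Big(1+\frac{|\bv-\bv_{\y}|}L\Big)^{-N}.
\]
For suitable $N$, the trivial bound $|S^f_q(\bv)|\le q^{11}$ shows that the terms with
$|\bv-\bv_{\y}|>P^\eta L$ contribute $O(P^{-10})$ to $E(R,\tau)$.

The other terms have $1\le|\bv|\ll P^{\eta-1}R\lambda$, so they occur only if
$R\lambda\gg P^{1-\eta}$. Moreover $R\lambda\ll Q^{1+2\eta}$, whence
$L\ll P^{2\eta}R^{1/3}$. For each $\y$ the relevant $\bv$ are therefore covered by
$O(P^{30\eta})$ cubes of side $R^{1/3}$. By Proposition~\ref{prop:average} with
$B=P^2$, these terms contribute
\[
\ll P^{31\eta}R^{-1-\gamma}\lambda^{-7/6}
\ll P^{32\eta-\gamma}R^{-1}\lambda^{\gamma-7/6}.
\]
Since $\int_\RR R^{-1}(1+|\tau|/R)^{\gamma-7/6}\dd\tau\ll1$, the total is
$O(P^{32\eta-\gamma}\log P)=o(1)$.
\end{proof}

Lemmas~\ref{lem:mainterm} and~\ref{lem:error} show that $N(P)\gg P^7$ as
$P\to\infty$. Any $\x$ counted by $N(P)$ gives a nontrivial integer zero
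$\bm\xi+W\x$ of $F$. This contradicts the assumption that $F$ is anisotropic, and
Theorem~\ref{thm:main} is proved.

\begin{thebibliography}{99}

\bibitem{SGA4} M. Artin, A. Grothendieck and J.-L. Verdier,
\emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}.
Lecture Notes in Math. \textbf{305}, Springer, 1973.

\bibitem{BBGW} D. Bonolis, T. Browning, J. Glas and V. Y. Wang,
The Artin--Davenport conjecture on cubic forms. arXiv:2610.08226.

\bibitem{Dav} H. Davenport, Cubic forms in sixteen variables.
\emph{Proc. Roy. Soc. London Ser. A} \textbf{272} (1963), 285--303.

\bibitem{Del} P. Deligne, La conjecture de Weil, II.
\emph{Publ. Math. IH\'ES} \textbf{52} (1980), 137--252.

\bibitem{Dem} V. B. Demyanov, On cubic forms in discretely normed fields.
\emph{Dokl. Akad. Nauk SSSR} \textbf{74} (1950), 889--891.

\bibitem{DW} R. Dietmann and T. D. Wooley, Systems of cubic forms: semistability,
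minimal models and local solubility. arXiv:2612.43720.

\bibitem{DFI} W. Duke, J. B. Friedlander and H. Iwaniec, Bounds for automorphic
$L$-functions. \emph{Invent. Math.} \textbf{112} (1993), 1--8.

\bibitem{Eke} T. Ekedahl, An infinite version of the Chinese remainder theorem.
\emph{Comment. Math. Univ. St. Paul.} \textbf{40} (1991), 53--59.

\bibitem{FK} \'E. Fouvry and N. Katz, A general stratification theorem for
exponential sums, and applications.
\emph{J. reine angew. Math.} \textbf{540} (2001), 115--166.

\bibitem{HB83} D. R. Heath-Brown, Cubic forms in ten variables.
\emph{Proc. London Math. Soc.} \textbf{47} (1983), 225--257.

\bibitem{HB96} D. R. Heath-Brown, A new form of the circle method, and its
application to quadratic forms.
\emph{J. reine angew. Math.} \textbf{481} (1996), 149--206.

\bibitem{HB07} D. R. Heath-Brown, Cubic forms in 14 variables.
\emph{Invent. Math.} \textbf{170} (2007), 199--230.

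\bibitem{Kem} G. R. Kempf, Instability in invariant theory.
\emph{Ann. of Math.} \textbf{108} (1978), 299--316.

\bibitem{Lew} D. J. Lewis, Cubic homogeneous polynomials over $p$-adic number
fields. \emph{Ann. of Math.} \textbf{56} (1952), 473--478.

\bibitem{MV} O. Marmon and P. Vishe, On the Hasse principle for quartic
hypersurfaces. \emph{Duke Math. J.} \textbf{168} (2019), 2727--2799.

\bibitem{RS} S. Raskin and G. Smith, Exceptional loci in Lefschetz theory.
arXiv:2106.10332.

\end{thebibliography}

\end{document}
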